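\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\F{\mathcal F}
\def\V{\mathcal V}
\def\CC{\mathcal C}
\def\PSL{\textnormal{PSL}}
\def\SL{\textnormal{SL}}
\def\SO{\textnormal{SO}}
\def\Tr{\textnormal{Tr}}
\def\length{\textnormal{length}}

\begin{document}

\title{Extremal surfaces in lattices of tube type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an irreducible cocompact lattice in a semisimple Lie group which has
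at least one Hermitian factor, and whose Hermitian factors are all of tube type.
Every class in $H_2(\Gamma;\Q)$ with nonzero Gromov--Thurston norm has a multiple
represented by a closed $\pi_1$-injective surface which realizes the norm.
\end{abstract}

\maketitle

\section{Introduction}

Every rational class $A$ in the second homology of a group has a multiple $nA$
represented by a closed surface $S$, and the Gromov--Thurston norm of $A$ measures how
small $-\chi(S)/n$ can be made. In an aspherical $3$-manifold the infimum is attained,
by theorems of Thurston \cite{Thurston} and Gabai \cite{Gabai}. Calegari \cite{Calegari}
observed that in any group, a surface attaining the infimum is $\pi_1$-injective, and
proposed this as an approach to Gromov's question on surface subgroups of hyperbolic
groups. He asked for which groups and which classes such {\em extremal} surfaces exist.
He found them in every rational class when the group is a hyperbolic graph of free
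groups with cyclic edge groups.

Both results rest on cutting the group into simpler parts. Irreducible lattices of
higher rank do not split, and their surface subgroups have been found in other ways.
Kahn--Labourie--Mozes \cite{KLM} extend the construction of Kahn--Markovic \cite{KM1} to
cocompact lattices in Lie groups satisfying a ``flip assumption''; see also Audibert
\cite{Audibert} and Luo--Yu \cite{LuoYu} for split groups. These constructions do not
prescribe the homology class of the surface. Liu--Markovic \cite{LM} do prescribe it in
closed hyperbolic $3$-manifolds, but do not minimize the genus.

In this paper we answer Calegari's question for irreducible cocompact lattices in groups
whose Hermitian factors are of tube type, such as $\PSL(2,\R)^k$, $\SO(2,n)$,
$\textnormal{SU}(n,n)$ and $\textnormal{Sp}(2n,\R)$. We show that {\em every rational
class of nonzero norm has an extremal surface} (Theorem~\ref{main}). For example, on the
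corresponding compact Shimura varieties, a multiple of the class of any algebraic curve
is represented by an injective surface which realizes the norm. The value of the norm
can already be deduced from Burger--Monod \cite{BM} and Clerc--{\O}rsted \cite{CO}; the
point is that it is attained. The result is most substantial in real rank two, where
$H_2$ can have arbitrarily large dimension, and it fails without the tube type
hypothesis (Remark~\ref{nontube}). Lattices of higher rank are not hyperbolic, and we
make no progress on Gromov's question itself.

Our surfaces are maximal in the sense of Burger--Iozzi--Wienhard \cite{BIW}, a property
which implies extremality and survives gluing. The proof has two parts. First we show
that suitable maximal surfaces with boundary can be closed up. As in \cite{KM1,KLM},
mixing supplies a family of pairs of pants whose boundaries nearly cancel, and as in
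\cite{KM2} the error must be corrected. We do this by finding a given surface inside a
definite proportion of the family, and appealing to convexity in finite dimensions.
Second, we show that a large flat parallelogram in the locally symmetric space can be
completed to a closed maximal surface at a cost close to its perimeter. So a cohomology
class which is nonnegative on all maximal surfaces has small integrals over flats, and
this forces it to be a combination of K\"ahler classes.

\section{Positive surfaces}

\subsection{The Gromov--Thurston norm}

For a group $\Gamma$ and a class $A\in H_2(\Gamma;\Q)$, set
$$\|A\|_1=\inf \frac{-2\chi(S)}{n}$$
where $S$ is a closed oriented surface without sphere components, possibly disconnected,
which maps to a $K(\Gamma,1)$ and represents $nA$ for some $n>0$. This agrees with the
$L^1$ pseudo-norm on real homology (\cite{Gabai}, Corollary~6.18). A surface attaining
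the infimum is {\em extremal} for $A$.

\subsection{Groups of tube type}\label{tube}

Throughout, $G$ is a connected semisimple Lie group with trivial center and no compact
factors. Its Hermitian simple factors are $G_1,\dots,G_k$, where $k\ge 1$, and all of
them are of tube type. We fix an irreducible cocompact lattice $\Gamma<G$, which is
torsion-free until \S\ref{final}.

We recall some standard facts; see \cite{FK}, \cite{Clerc}, \cite{CO} and \cite{BIW}.
The symmetric space of $G_i$ is a tube $V_i+\sqrt{-1}D_i$, where $D_i$ is the open cone
of positive elements in a Euclidean Jordan algebra $V_i$. Its Shilov boundary $\F_i$ is a
compact homogeneous space which contains $V_i$ as a dense open set, and has a
distinguished point $\infty$. The Maslov index, divided by the rank, is an invariant
alternating cocycle $\beta_i:\F_i^3\to[-1,1]\cap\Q$. One has $\beta_i(v,v',\infty)=1$
exactly when $v,v'\in V_i$ and $v'-v\in D_i$.

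For $z\in\F_i$, the cocycle $\frac12\beta_i(\gamma_0z,\gamma_1z,\gamma_2z)$ defines a
class $\kappa_i\in H^2(\Gamma;\Q)$ independent of $z$. It is a nonzero multiple of the
K\"ahler class of the $i$th factor, and the K\"ahler forms span the $G$-invariant
$2$-forms on the symmetric space. Conjugating the complex structure on one factor changes
the sign of $\beta_i$ and $\kappa_i$. Since $|\beta_i|\le1$,
\begin{equation}\label{lower}
\|A\|_1\ge 2\max_i|\kappa_i(A)|.
\end{equation}

Let $\F,V,D$ be the products of the $\F_i,V_i,D_i$. The group $G$ acts on $\F$, the
non-Hermitian factors acting trivially. Write $v<v'$ if $v'-v\in D$, and identify
$t\in\R$ with $t$ times the unit of $V$. A copy of $\PSL(2,\R)$ in $G$ acts in the usual
way on the circle $\R\cup\infty\subset\F$. Let $w$ be its element $t\mapsto-1/t$. Choose
a maximal compact subgroup $K$ whose Cartan involution extends the usual one of
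$\PSL(2,\R)$, so that $w\in K$. Let $o\in G/K$ be the basepoint, and put
$X=\Gamma\backslash G$ and $Y=X/K$.

The stabilizer $L$ of $(0,\infty)$ has finitely many components, acts linearly on $V$
preserving $D$, and contains the dilations in its center. Let $U^+$ be the group of
translations of $V$, and let $U^-=wU^+w$. A pair of points is {\em transverse} if it is a
translate of $(0,\infty)$. The points transverse to $\infty$ are those of $U^+0=V$, and
the points transverse to $0$ are those of $U^-\infty$. The set
$$\Omega=U^-LU^+=\{g : g\infty\text{ is transverse to }0\}$$
is open, and multiplication $U^-\times L\times U^+\to\Omega$ is a diffeomorphism.
Finally, $v\mapsto-v$ extends to an involution $\sigma$ of $\F$ which changes the sign of
every $\beta_i$. It induces an automorphism of $G$, also called $\sigma$, which preserves
$U^\pm$ and fixes $w$ and every element of $L$.

\begin{definition}
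A tuple in $\F$ is {\em positive} if every $\beta_i$ equals $1$ on each of its ordered
subtriples. Let $I(p,q)$ be the set of $z$ for which $(p,z,q)$ is positive.
\end{definition}

Positivity is invariant under $G$ and under cyclic permutation. By the cocycle identity,
$(v_1,\dots,v_m,\infty)$ is positive if and only if $v_1<\dots<v_m$. It follows that
positivity is an open condition, and implies pairwise transversality. The next lemma is
well known; compare \cite{BT} and \cite{GLW}.

\begin{lemma}\label{order}
\begin{enumerate}
\item If $(p,z_1,\dots,z_m,q)$ and $(q,z'_1,\dots,z'_n,p)$ are positive, so is
$(p,z_1,\dots,z_m,q,z'_1,\dots,z'_n)$.
\item If $(p,p',q',q)$ is positive, then $I(p',q')$ is open and nonempty, and its closure
lies in $I(p,q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Move $q$ to $\infty$. In (1) we get $z'_1<\dots<z'_n<p<z_1<\dots<z_m$. By (1), the set
$I(p',q')$ in (2) is the bounded set $\{z: p'<z<q'\}$, whose closure lies in
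$p'+\overline D\subset p+D$.
\end{proof}

\subsection{Good elements}

Fix a compact symmetric neighborhood $L_1$ of the identity in $L$ which generates $L$ and
satisfies $wL_1w=L_1$. Fix norms on the vector groups $U^\pm$. Let $a$ be a dilation, so
large that for every $b$ in the set $B=aL_1$:
\begin{itemize}
\item conjugation by $b$ on $U^-$, and by $b^{-1}$ on $U^+$, has norm at most $1/2$;
\item $b(1)>2$.
\end{itemize}
The same then holds for all $b\in B^n=a^nL_1^n$. Write $g^\dagger=wg^{-1}w$, so that
$a^\dagger=a$ and $B^\dagger=B$.

\begin{definition}
A {\em track} of length $n\ge1$ for $\gamma\in\Gamma$ is a sequence
$x_0,\dots,x_n=\gamma x_0$ in $G$ with $x_{j-1}^{-1}x_j\in B$. If there is one, $\gamma$
is {\em good of length $n$}. We also regard the track as the piecewise geodesic loop in
$Y$ through the points $x_jo$.
\end{definition}

A good element fixes $\gamma^-=x_0(0)$ and $\gamma^+=x_0(\infty)$, and
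$\gamma^jz\to\gamma^+$ for every $z$ in the dense open set of points transverse to
$\gamma^-$. So $\gamma^\pm$ depend only on $\gamma$. The sequence $x_nw,\dots,x_0w$ is a
track for $\gamma^{-1}$, and gives the reversed loop.

We need a version of the Anosov closing lemma.

\begin{lemma}\label{closing}
Let $E\subset\Omega$ be compact and let $r\ge2$. There are $R_0$ and $C$ with the
following property. Suppose that
$$x^{-1}\gamma x=\ell_1c_1\ell_2c_2\cdots\ell_rc_r$$
where $c_i\in E$, $\ell_1\in B^n$, $\ell_2=\dots=\ell_r=a^R$ and $n,R\ge R_0$. Then there
is $x'\in G$ with $x'^{-1}\gamma x'\in\ell_1B^{(r-1)R}$, so $\gamma$ is good of length
$n+(r-1)R$. Moreover, whenever $\ell_1=\ell'\ell''$ with $\ell'\in B^j$ and
$\ell''\in B^{n-j}$, we have $d(x\ell'o,x'\ell'o)\le C$.
\end{lemma}
\begin{proof}
Extend $\ell_i,c_i$ periodically. Put $y_1=x$ and $y_{i+1}=y_i\ell_ic_i$, so that
$y_{i+r}=\gamma y_i$. Choose closed balls $J^+$ about $\infty$ and $J^-$ about $0$ with
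$EJ^+\subset U^-\infty$ and $E^{-1}J^-\subset U^+0$. For large $R_0$, the maps
$\ell_ic_i$ send $J^+$ into itself, and the maps $\ell_{i+1}^{-1}c_i^{-1}$ send $J^-$ into
itself. Brouwer's theorem gives $r$-periodic sequences $p_i\in J^+$ and $q_i\in J^-$ with
$$p_i=\ell_ic_ip_{i+1},\qquad \ell_{i+1}q_{i+1}=c_i^{-1}q_i.$$
Thus the pair $(y_i\ell_iq_i,y_ip_i)$ does not depend on $i$.

Write $p_i=u_i\infty$ with $u_i\in U^-$. Since
$\ell_i^{-1}u_i\ell_i\infty=c_ip_{i+1}$, the element $\ell_i^{-1}u_i\ell_i$ is bounded in
terms of $E$, and $u_i$ is as small as we like. Hence $u_i^{-1}\ell_iq_i=v_i0$ for a
bounded $v_i\in U^+$. For any factorization $\ell_i=\ell'\ell''$ into products of elements
of $B$, both $\ell'^{-1}u_i\ell'=\ell''(\ell_i^{-1}u_i\ell_i)\ell''^{-1}$ and
$\ell'^{-1}v_i\ell'$ are bounded.

The elements $y_i'=y_iu_iv_i$ all take $(0,\infty)$ to the same pair. Therefore
$$m_i=(y_i'\ell_i)^{-1}y'_{i+1}=(\ell_i^{-1}u_iv_i\ell_i)^{-1}c_iu_{i+1}v_{i+1}$$
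is a bounded element of $L$. Put $x'=y_1'$. Then
$x'^{-1}\gamma x'=\ell_1a^{(r-1)R}m_1\cdots m_r$, and $m_1\cdots m_r\in L_1^{R}$ if $R_0$
is large. The last assertion holds because $\ell'^{-1}u_1v_1\ell'$ is bounded.
\end{proof}

\subsection{Pieces}

Let $S$ be a compact connected oriented surface, not a sphere or a torus. Its universal
cover compactifies to a closed disk. The oriented boundary circle of this disk contains
the lifts of $\partial S$, and the fixed points $\alpha^\pm$ of each nontrivial
$\alpha\in\pi_1(S)$. A {\em boundary element} is the positive generator of the stabilizer
of a lift of a boundary component.

\begin{definition}
A {\em positive structure} on $S$ consists of a homomorphism $\varphi:\pi_1(S)\to\Gamma$,
an invariant subset $\Lambda$ of the circle with at least three points, and an equivariant
map $\xi:\Lambda\to\F$ taking cyclically ordered triples to positive triples. We call $S$
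a {\em piece} if $\chi(S)<0$, and if for each boundary element $\alpha$, the element
$\varphi(\alpha)$ is good, $\alpha^\pm\in\Lambda$, and
$\xi(\alpha^\pm)=\varphi(\alpha)^\pm$.
\end{definition}

\begin{lemma}\label{maximal}
If $S$ is a closed piece, then $\varphi$ is injective and $\kappa_i(S)=-\chi(S)$ for
every $i$.
\end{lemma}
\begin{proof}
The map $\xi$ is injective and $\pi_1(S)$ acts faithfully on $\Lambda$, so $\varphi$ is
injective. The pullback of $\beta_i$ to an orbit in $\Lambda$ is the orientation cocycle
of the circle, whose value on $[S]$ is $-2\chi(S)$.
\end{proof}

Suppose two boundary components of a collection of pieces represent mutually inverse
conjugacy classes in $\Gamma$. Glue them, using any conjugation which identifies the two
elements, and discard the points of $\Lambda$ on their lifts. {\em The result is again a
collection of pieces}. Indeed, the maps $\xi$ agree at the endpoints of each glued line.
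Any three points lie in a finite connected union of universal covers of the original
pieces, and Lemma~\ref{order}(1) applies inductively.

The following lemma will be used to recognize pieces.

\begin{lemma}\label{endpoints}
Let $S$ have a positive structure and $\chi(S)<0$. Let $\alpha$ be a boundary element with
$\varphi(\alpha)$ good. Suppose $\Lambda$ meets the corresponding lift of $\partial S$ but
does not contain $\alpha^\pm$. Then the positive structure extends to the orbits of
$\alpha^\pm$, with $\xi(\alpha^\pm)=\varphi(\alpha)^\pm$.
\end{lemma}
\begin{proof}
The set $\Lambda$ meets both arcs between $\alpha^-$ and $\alpha^+$, so it accumulates at
$\alpha^+$ from both sides. Let $(p,\alpha^+,q)$ be cyclically ordered, with
$p,q\in\Lambda$. Choose $p',q'\in\Lambda$ near $\alpha^+$ with $(p,p',\alpha^+,q',q)$
cyclically ordered. Then $\alpha$ takes the arc from $p'$ to $q'$ into its interior, so
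$\varphi(\alpha)$ takes the open set $I(\xi p',\xi q')$ into itself. This set contains a
point transverse to $\varphi(\alpha)^-$, so its closure contains $\varphi(\alpha)^+$. By
Lemma~\ref{order}(2), $\varphi(\alpha)^+\in I(\xi p,\xi q)$.

Thus $\alpha^+$ can be added to $\Lambda$. The argument still works if $p$ or $q$ is a
point added earlier, so we may add all the translates of $\alpha^\pm$, one at a time.
\end{proof}

\subsection{Ports and bands}

Our pieces come from a Schottky construction like that of \cite{BT}.

\begin{definition}
A {\em port} of a positive structure is a closed arc in a lift of $\partial S$ which meets
$\Lambda$ exactly in its endpoints, together with an element $x\in G$ such that $\xi$ takes
the initial and terminal endpoints to $x(1)$ and $x(-1)$. We name the port by $x$. Ports
always come in disjoint equivariant families.
\end{definition}

If $x$ is a port, Lemma~\ref{order}(1) allows us to insert $x\infty$ between $x(1)$ and
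$x(-1)$. So if $x,y$ are distinct ports, $x\infty$ is transverse to $y\infty$; that is,
the {\em corner} $wx^{-1}y$ lies in $\Omega$.

The set of $b\in G$ for which $(1,b(1),b(-1),-1)$ is positive is open and contains $a$. It
is a semigroup by Lemma~\ref{order}(1). From now on $N\subset\Omega$ denotes a compact
neighborhood of the identity, invariant under $\dagger$ and $\sigma$, and so small that
$NaN$ lies in this semigroup. In each construction we first choose $N$ small, and then an
integer $R$ large.

\begin{definition}
A {\em band} from a port $x$ to a port $x'$, possibly on another surface, is an element
$\gamma\in\Gamma$ whose {\em label} $b=x^{-1}\gamma x'w$ lies in $Na^RNa^RN$.
\end{definition}

In this case $\gamma^{-1}$ is a band from $x'$ to $x$ with label $b^\dagger$, and the
quadruple
$$(x(1),\gamma x'(-1),\gamma x'(1),x(-1))=x\cdot(1,b(1),b(-1),-1)$$
is positive. Attach an oriented $1$-handle along the two ports, so that in the universal
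cover it joins $x$ to $\gamma x'$. By Lemma~\ref{order}(1), the new surface has a positive
structure. If a loop alternately crosses bands and runs between distinct ports, its
holonomy is conjugate in $G$ to the alternating product of the labels and the corners.

\begin{construction}[Collars]\label{collar}
Suppose $x^{-1}\gamma x=\ell\in B^n$. Choose $g_1,\dots,g_m\in\PSL(2,\R)$ with
$$1<g_1(1)<g_1(-1)<\dots<g_m(1)<g_m(-1)<2.$$
Since $\ell(1)>2$, the translates of these points by powers of $\ell$ form a chain in $D$.
We obtain a positive structure on an annulus, in which the two ends of the universal cover
go to $\gamma^\pm$. One boundary component carries the ports $\gamma^jxg_i$, and the other
represents $\gamma^{-1}$. This is a {\em collar} of $\gamma$. It can be glued, as above, to
a boundary component of a piece which represents $\gamma$.
\end{construction}

\section{Closing up}

\subsection{Mixing}

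Normalize Haar measure so that $X$ has volume $1$. For $\psi\in C_c(G)$ put
$\Theta_\psi(x,y)=\sum_{\gamma\in\Gamma}\psi(x^{-1}\gamma y)$. Since $\Gamma$ is cocompact,
$|\Theta_\psi|\le C\|\psi\|_\infty$, where $C$ depends only on a compact set containing
the support. In convolutions, a group element stands for its Dirac mass.

\begin{theorem}[Exponential mixing]\label{mixing}
There is $\delta>0$ such that if $\phi,\phi'\in C_c^\infty(G)$ have integral $1$, then
$\Theta_{\phi*a^R*\phi'}(x,y)=1+O(e^{-\delta R})$ uniformly in $x$ and $y$.
\end{theorem}

The left side is the matrix coefficient $\int_X\Theta_\phi(x,z)\Theta_{\phi'}(za^R,y)\,dz$
of smooth functions with uniformly bounded derivatives. So the theorem follows from the
strong spectral gap for irreducible lattices \cite{KS} and the resulting decay of matrix
coefficients (\cite{KlM}, \S~3). We take $\delta\le\log2$. In particular, for given $N$ and
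large $R$, there is a band between any two ports.

\subsection{Shortening the boundary}

\begin{lemma}\label{shorten}
There is $n_0$ with the following property. Given a track of length $n>n_0$ for $\gamma$,
there is a piece $S$ with one boundary component representing $\gamma^{-1}$, and at most
$n$ others, all good of length at most $n_0$. Its holonomy is induced by a Lipschitz map
$S\to Y$ of area $O(n\log n)$, which takes the first boundary component to the reverse of
the given track, and the others to tracks of length at most $n_0$.
\end{lemma}
\begin{proof}
Fix $g\in\PSL(2,\R)$ with $1<g(1)<g(-1)<2$. Then $g\infty\in(1,2)$, so $g$ and $wg^{-1}$
lie in $\Omega$. Fix $N$ so that $E=N\cup gN\cup Nwg^{-1}$ lies in $\Omega$. Fix $R$ large
enough for Lemma~\ref{closing} with $r=3$, and for bands to exist.

Let the track start at $x$. Cut it into halves of lengths $n_1,n_2$ differing by at most
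one, so that $x^{-1}\gamma x=\ell_1\ell_2$ with $\ell_i\in B^{n_i}$. As in
Construction~\ref{collar}, there is an annulus with ports $xg$ and $x\ell_1g$. Join these
by a band. The result is a pair of pants with one cuff representing $\gamma^{-1}$. The
holonomies of the other two are conjugate into the sets
$$\ell_i\,(gN)\,a^R\,N\,a^R\,(Nwg^{-1}).$$
If $n_0$ is large, they are good of length $n_i+2R$ by Lemma~\ref{closing}. So the pair of
pants is a piece by Lemma~\ref{endpoints}.

Map the core of the annulus to the given track, and the core of the band to a path of
bounded length. By Lemma~\ref{closing}, each of the two new boundary cycles of this graph
stays within bounded distance of a track, synchronously. Joining them by geodesic
homotopies gives a map of area $O(n)$.

Now repeat the construction on any new cuff of length greater than $n_0$, and glue. Call
the length minus $4R$ the {\em excess}. Each step divides the excess into two nearly equal
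parts, which are positive if $n_0$ is large. So there are $O(\log n)$ generations, and at
every stage there are at most $n$ new cuffs, of total length $O(n)$.
\end{proof}

Call a conjugacy class {\em short} if it is good of length at most $n_0$. By
cocompactness there are finitely many short classes.

Let $\V$ be the real vector space spanned by the conjugacy classes $[\gamma]$ of $\Gamma$,
subject to $[\gamma^{-1}]=-[\gamma]$, with the $\ell^1$ norm. Let $\V_0$ be the span of the
short classes. Each piece has a boundary $\partial S\in\V$. Let $\CC$ be the cone of finite
nonnegative combinations of such boundaries, and put $\CC_0=\CC\cap\V_0$. If a finite
collection of pieces has total boundary $0$, then two copies of it can be glued into a
closed surface. (The second copy takes care of classes conjugate to their inverses.)

\subsection{Random pairs of pants}

A {\em tripod} is a disk with a positive structure and three ports, listed in cyclic order.
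Let $t$ be a pair of tripods $(g_1,g_2,g_3)$ and $(g'_3,g'_2,g'_1)$. Given $x,y\in G$ and
bands $\gamma_i$ from $xg_i$ to $yg_i'$, with labels $b_i$, we get a pair of pants with
boundary
$$\partial(\gamma_1,\gamma_2,\gamma_3)=
[\gamma_2\gamma_1^{-1}]+[\gamma_3\gamma_2^{-1}]+[\gamma_1\gamma_3^{-1}].$$
For the first cuff,
\begin{equation}\label{cuff}
(xg_2)^{-1}\gamma_2\gamma_1^{-1}(xg_2)=b_2\,c'\,b_1^\dagger\,c,\qquad
c=wg_1^{-1}g_2,\quad c'=wg_2'^{-1}g_1',
\end{equation}
and similarly for the others. Take $N$ so small that $NcN\subset\Omega$ for all six corners
$c$. For large $R$, Lemmas~\ref{closing} and~\ref{endpoints} show that the pair of pants is
a piece, with cuffs good of length $4R$.

Let $\phi\ge0$ be a smooth function supported in $N$, invariant under $\dagger$ and
$\sigma$, with integral $1$ and positive at the identity. Put
$\psi=\phi*a^R*\phi*a^R*\phi$, and
$$\Pi_t=\int_{X\times X}\sum_{\gamma_1,\gamma_2,\gamma_3}
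\psi(b_1)\psi(b_2)\psi(b_3)\,\partial(\gamma_1,\gamma_2,\gamma_3)\,dx\,dy.$$
Only finitely many triples contribute when $x,y$ lie in a compact set, so $\Pi_t\in\CC$.

Since $\sigma$ reverses cyclic order, $(\sigma g_3,\sigma g_2,\sigma g_1)$ and
$(\sigma g_1',\sigma g_2',\sigma g_3')$ form another pair of tripods, which we call
$\sigma t$. The automorphism $\sigma$ is the ``reflexion'' of \cite{KLM}. Their flip
assumption requires it to be inner, which it is not here.

\begin{lemma}\label{balance}
$\|\Pi_t+\Pi_{\sigma t}\|=O(e^{-\delta R})$.
\end{lemma}
\begin{proof}
For $\Psi\in C_c(G)$ define
$\Tr(\Psi)=\int_X\sum_\gamma\Psi(x^{-1}\gamma x)[\gamma]\,dx\in\V$. This is unchanged by
conjugating $\Psi$, and hence by cyclically permuting the factors of a convolution. If
$f,f'$ are supported in a fixed compact set, then for all $g,g'\in G$,
\begin{equation}\label{trace}
\|\Tr(f*g*f'*g')\|\le\sup\Theta_{|f|}\cdot\sup\Theta_{|f'|}\le C\|f\|_\infty\|f'\|_\infty.
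\end{equation}

Consider the contribution of $[\gamma_2\gamma_1^{-1}]$ to $\Pi_t$. By
Theorem~\ref{mixing}, the sum of $\psi(b_3)$ over $\gamma_3$ is $1+O(e^{-\delta R})$, and
the other two sums are bounded. Replace this sum by $1$, unfold the integral over $y$, and
use \eqref{cuff} and $\psi^\dagger=\psi$. Up to an error $O(e^{-\delta R})$, the
contribution is
$$\Tr(\psi*c'*\psi*c)=\mathbb E\,\Tr(\phi*a^Rd'a^R*\phi*a^Rda^R),$$
where $d=h_1ch_2$ and $d'=h_3c'h_4$, and the $h_i$ are independent with density $\phi$.

In $\sigma t$ the cyclic orders are reversed, so the corresponding cuff is
$[\gamma_1\gamma_2^{-1}]=-[\gamma_2\gamma_1^{-1}]$. Since $\phi$ is $\sigma$-invariant, its
contribution is minus the same expression, with $\sigma d,\sigma d'$ in place of $d,d'$.

Write $d=umv$ and $d'=u'm'v'$ in $U^-LU^+$. All these factors are bounded, and
$$a^Rda^R=(a^Rua^{-R})\,a^{2R}m\,(a^{-R}va^R).$$
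The outer factors are within $O(2^{-R})$ of the identity. Absorbing them into the adjacent
copies of $\phi$ changes these functions by $O(2^{-R})$ in the sup norm. Do the same for
$d'$. By \eqref{trace},
$$\Tr(\phi*a^Rd'a^R*\phi*a^Rda^R)=\Tr(\phi*a^{2R}m'*\phi*a^{2R}m)+O(2^{-R}).$$
Applying $\sigma$ to $d$ and $d'$ does not change $m$ or $m'$, so the main terms cancel.
The other two cuffs are treated in the same way.
\end{proof}

\subsection{The cone of boundaries}

\begin{proposition}\label{subspace}
The cone $\CC_0$ is a linear subspace of $\V_0$.
\end{proposition}
\begin{proof}
Let $P$ be a piece with nonempty boundary. We claim that there are vectors
$e'_R\in\V_0$ tending to $0$, with $e'_R-\partial P\in\CC$.

First, $P$ has a triangulation with vertices on the boundary in which each triangle has
three distinct vertices. To see this, cut $P$ into a disk along disjoint arcs. Mark their
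endpoints, and two more points on each boundary component. Then cone the resulting polygon
from one of the extra points.

Glue collars to $P$, to obtain a surface $Q\cong P$ with a positive structure and one port
at each vertex. Let $Q'$ be a second copy of $Q$, with the same positive structure. Choose
an orientation reversing homeomorphism $\tau:Q\to Q'$ which takes each boundary component to
its copy, and ports to ports. Join each port of $Q$ to its image under $\tau$ by a band, and
call the result $\Sigma$.

There are two ways to decompose $\Sigma$. Each edge of the triangulation, together with
its image under $\tau$ and two bands, forms a simple closed curve. These curves cut $\Sigma$
into pairs of pants $P_t$, one for each triangle. Here $t$ is the pair of tripods given by
the ports of a lift of the triangle and of a lift of its image under $\tau$. There are
finitely many such $t$, and they do not depend on the bands. Take $N$ small and $R$ large
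enough for all of them. In particular, the components of $\partial\Sigma$ are good.

On the other hand, $\Sigma$ is the union of two copies of $P$ and some surfaces consisting
of two collars joined by bands. The latter are pieces by Lemma~\ref{endpoints}. Hence
\begin{equation}\label{plant}
\sum_t\partial P_t-\partial P=\partial\Sigma-\partial P\in\CC.
\end{equation}

Now choose the bands at random. Let $\phi_0\ge0$ be smooth with integral $1$ and very small
support about the identity, and put $\psi_0=\phi_0*a^R*\phi*a^R*\phi_0$. Since $\phi$ is
positive at the identity, there are $\epsilon_0>0$ and a neighborhood $N_0$ of the identity,
independent of $R$, with
$$\psi(hbh')\ge\epsilon_0\psi_0(b)\quad\text{for all }b\in G\text{ and }h,h'\in N_0.$$
Choose the bands independently, each with probability proportional to the value of $\psi_0$
on its label. The normalizing constants tend to $1$ by Theorem~\ref{mixing}. The three bands
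of $P_t$ are independent, because the vertices of the triangle are distinct.

Compare the distribution of $P_t$ with the integral defining $\Pi_t$. Moving $x$ and $y$
slightly away from the identity multiplies each label on both sides by elements of $N_0$,
and does not change $\partial(\gamma_1,\gamma_2,\gamma_3)$. So there is $\epsilon>0$,
independent of $R$, such that each triple has weight in $\Pi_t$ at least $\epsilon$ times
its probability. Thus $\Pi_t-\epsilon\,\mathbb E\,\partial P_t\in\CC$. By \eqref{plant}, the
vector
$$e_R=\epsilon^{-1}\sum_t(\Pi_t+\Pi_{\sigma t})$$
satisfies $e_R-\partial P\in\CC$.

By Lemma~\ref{balance}, $e_R=\sum s_j[\gamma_j]$, where the $\gamma_j$ are good of length
$4R$, the $s_j$ are positive, and $\sum s_j=O(e^{-\delta R})$. Add $s_j$ times the boundary
of the piece which Lemma~\ref{shorten} provides for $\gamma_j$. We get $e_R'\in\V_0$ of norm
$O(Re^{-\delta R})$, with $e_R'-\partial P\in\CC$. This proves the claim.

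Given $v\in\CC_0$, apply the claim to each piece in an expression for $v$. It follows that
$-v$ is in the closure of $\CC_0$. So this closure is a linear subspace. A dense convex
subset of a finite dimensional vector space is the whole space, and the proposition follows.
\end{proof}

\begin{corollary}\label{closeup}
There are a constant $C$ and a finite list of pieces with short boundary, with the following
property. Let $S$ be a piece with $m$ boundary components, all short. Then for some $M\ge1$,
one can glue $M$ copies of $S$ and at most $CMm$ pieces from the list into a union of closed
pieces.
\end{corollary}
\begin{proof}
The condition that $\sum s_j\partial S_j$ lie in $\V_0$ is a linear system in the $s_j$ with
integer coefficients. So $\CC_0$ is generated, as a cone, by the boundaries of finite
collections of pieces. After doubling such a collection we can glue up all its boundary
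components which are not short. By Proposition~\ref{subspace} we may therefore choose finitely
many collections with short boundary, whose boundaries are positive rational multiples of the
vectors $\pm v_j$, where $v_j$ is a rational basis of $\CC_0$. Then $-\partial S$ is a
nonnegative rational combination of these boundaries, with coefficients $O(m)$. Clear
denominators, double, and glue.
\end{proof}

\section{Extremal surfaces}

\subsection{Flat parallelograms}

Suppose for now that $G$ has real rank two. Let $T\cong\R^2$ be a split torus which contains
$a$ and for which $To$ is a flat. Then $T\subset L$, and $B\cap T$ is a neighborhood of $a$ in
$T$. Fix linearly independent elements $b,b'\in B\cap T$. For $x\in G$ let $F_m(x)$ be the flat
parallelogram in $G/K$ with vertices $xo$, $xb^mo$, $xb^mb'^mo$ and $xb'^mo$. We do not
distinguish a form on $Y$ from its lift to $G/K$.

\begin{lemma}\label{flat}
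Let $\omega$ be a closed $2$-form on $Y$ whose integral over every closed piece is
nonnegative. Then there is $C$ such that for all $x\in G$ and $m\ge2$,
\begin{equation}\label{iso}
\Big|\int_{F_m(x)}\omega\Big|\le Cm\log m.
\end{equation}
\end{lemma}
\begin{proof}
We may assume $m$ is large. Fix $N$ and a large $R$, independent of $x$ and $m$. By
Theorem~\ref{mixing} there is $\gamma\in\Gamma$ with $x^{-1}\gamma x\in b^mb'^mNa^RN$. Let
$x'$ be given by Lemma~\ref{closing}. Then $\gamma$ has two tracks of length $2m+R$ starting at
$x'$. One begins with $b^m$ followed by $b'^m$, the other begins with $b'^m$ followed by $b^m$,
and they agree thereafter. They are homotopic across $F_m(x')$.

Apply Lemma~\ref{shorten} to the first track and to the reverse of the second, and glue the two
pieces along this homotopy. We obtain a piece $S$ mapping to $Y$, with $O(m)$ short boundary
components of bounded length, and with
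$$\int_S\omega=\pm\int_{F_m(x')}\omega+O(m\log m).$$
Interchanging the two tracks gives the other sign.

Close up $M$ copies of $S$ as in Corollary~\ref{closeup}. The pieces from the list, and the
annuli joining matching boundary loops, can be mapped with total area $O(Mm)$. The integral of
$\omega$ over the closed surface is nonnegative, so $\int_S\omega\ge-O(m)$. This proves
\eqref{iso} for $x'$. By the last assertion of Lemma~\ref{closing}, the boundaries of $F_m(x)$
and $F_m(x')$ cobound an annulus of area $O(m)$. Since $\omega$ is exact on $G/K$, we get
\eqref{iso} for $x$.
\end{proof}

\subsection{Forms with small integrals over flats}

\begin{proposition}\label{rigid}
Suppose $G$ has real rank two. A closed $2$-form on $Y$ which satisfies \eqref{iso} is
cohomologous to a $G$-invariant form.
\end{proposition}
\begin{proof}
The invariant form $\int_Xx^*\omega\,dx$ also satisfies \eqref{iso}. Subtracting it, we may
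assume $\int_Xx^*\omega\,dx=0$, and we must show that $\omega$ is exact.

By the classification of tube domains of rank at most two, there are two cases. Either
$G=H_1\times H_2$, where $H_1=\PSL(2,\R)$ and $H_2$ has rank one, or $G$ is locally isomorphic to
$\SO(2,n)$ with $n\ge3$. In the second case let $H_1=H_2=\SL(2,\R)$, and map $H_1\times H_2$ to
$G$ through $\SO(2,2)$. In both cases the orbit of $o$ under $H=H_1\times H_2$ is a totally
geodesic product $Z=Z_1\times Z_2$, where $Z_1$ is a hyperbolic plane and $Z_2$ has rank one. By
Moore's ergodicity theorem, the only $H_i$-invariant vectors in $L^2(X)$ are the constants.

An {\em equivariant form} is a smooth form $\theta$ on $Z$ with values in $L^2(X)$, thought of as
a family $(\theta_x)_{x\in X}$, such that $\theta_{xh}=h^*\theta_x$ for $h\in H$. Pulling back
$\omega$ by the maps $z\mapsto xz$ gives such a form, which we still call $\omega$. The inner
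product $\int_X\langle\theta_x,\theta_x'\rangle\,dx$ is the same at every point of $Z$, and makes
$d$ and $d^*$ adjoint. We use the same language for $H_1$ and $Z_1$.

By Kuga's lemma (\cite{BW}, Chapter~II, \S~2), the Laplacian acts on equivariant forms through
the Casimir operator on $L^2(X)$, whose spectral projections commute with $H$. So under the heat
flow, $\omega$ changes by exact equivariant forms and converges to a smooth harmonic form $\eta$,
its orthogonal projection to the kernel. The Laplacian is the sum of the nonnegative Laplacians of
the two factors. Hence each bidegree component of $\eta$ is closed and coclosed in each variable.
The $(2,0)$ component then takes $H_2$-invariant values, which are constant on $X$ and have mean
zero. So it vanishes, and so does the $(0,2)$ component. Thus $\eta$ has bidegree $(1,1)$, and
$\langle\omega,\eta\rangle=\|\eta\|^2$.

\vskip 12pt

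We show that $\eta=0$, using the principle that a nonzero harmonic cocycle grows like the square
root of the distance; compare \cite{CTV}. For $p,q\in Z_2$ and an equivariant $2$-form $\theta$,
let $\theta^{pq}$ be the equivariant $1$-form on $Z_1$ obtained by integrating $\theta$ along the
geodesic $[p,q]$. Put
$$\mathcal B(p,q;p',q')=\langle\omega^{pq},\eta^{p'q'}\rangle.$$
This function is smooth and $H_2$-invariant. In the pair $(p',q')$ it is additive under
concatenation and harmonic in each point, because $\eta$ is closed and coclosed along $Z_2$. It is
also additive in $(p,q)$: by Stokes' theorem $\omega^{pq}+\omega^{qs}+\omega^{sp}$ is the
differential of an equivariant function, whereas $\eta^{p'q'}$ is coclosed.

Since $Z_2$ has rank one, $\Phi=\mathcal B(p,q;p,q)$ depends only on $r=d(p,q)$. Its Laplacian in
$q$ is the sum of three terms. The term from the fourth argument vanishes. The mixed term is
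$2\langle\omega,\eta\rangle$. The term from the second argument is independent of the first
argument, by additivity. As a function of $p$ it is therefore harmonic, radial about $q$, and zero
at $p=q$; so it vanishes too. Hence $\Phi''+\mu(r)\Phi'=2\|\eta\|^2$, where $\mu(r)$ is the mean
curvature of the sphere of radius $r$, which has a limit $\mu_\infty>0$. It follows that
\begin{equation}\label{growth}
\lim_{r\to\infty}\frac{\langle\omega^{pq},\eta^{pq}\rangle}{r}=\frac{2\|\eta\|^2}{\mu_\infty}.
\end{equation}
The same argument with $\eta$ in place of $\omega$ gives $\|\eta^{pq}\|=O(\sqrt r)$.

Next we bound the left side of \eqref{growth}. Let $r\ge2$, and let $J\subset Z_1$ be a geodesic
of length $s$. The image under $x$ of the rectangle $J\times[p,q]$ lies in a translate of the flat
$To$. Tile it by the maximal dyadic parallelograms of the form $F_{2^j}(y)$ which it contains,
with $j\ge1$. There are $O(2^{-j}(s+r))$ tiles of size $2^j$, only $j=O(\log r)$ occurs, and the
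part not covered has area $O(s+r)$. So \eqref{iso} gives
$$\Big|\int_J\omega_x^{pq}\Big|=O\big((s+r)\log^2r\big).$$
Up to sign, $d\omega_x^{pq}$ is the difference of the restrictions of $\omega_x$ to $Z_1\times q$
and $Z_1\times p$, so it is uniformly bounded. In the hyperbolic plane, the geodesic cone on a path
has area at most a constant times the length of the path. Therefore, for some $M=O(\log^2r)$ and
{\em every} piecewise smooth path $\lambda$ in $Z_1$,
$$\int_\lambda\omega_x^{pq}\le M(\length(\lambda)+r).$$
Let $f_x(z)$ be the supremum of $\int_\lambda\omega_x^{pq}-M\,\length(\lambda)$ over paths
$\lambda$ starting at $z$. This is a bounded measurable equivariant function, uniformly Lipschitz
on $Z_1$, and $|\omega^{pq}+df|\le M$ almost everywhere. Since $\eta^{pq}$ is coclosed,
$$|\langle\omega^{pq},\eta^{pq}\rangle|=|\langle\omega^{pq}+df,\eta^{pq}\rangle|
=O(\sqrt r\log^2r).$$
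Comparing with \eqref{growth}, we get $\eta=0$.

\vskip 12pt

If $G=H$, then $\eta$ is the harmonic representative of $\omega$ on $Y$, and we are done.
Otherwise $Y$ is a compact K\"ahler manifold of complex dimension $n$; let $\omega_K$ be its
K\"ahler form. As an equivariant form, $\omega$ is a limit of exact forms. So for every closed
$2$-form $\omega'$ on $Y$, the value of $\omega\wedge\omega'$ on the complex $2$-plane
$x\cdot T_oZ$ has mean zero over $x\in X$.

Identify the tangent space at $o$ with $\C^n$, on which $K$ acts through
$\textnormal U(1)\cdot\SO(n)$, so that $T_oZ=\C e_1+\C e_2$. Every coordinate plane
$\C e_i+\C e_j$ is a $K$-translate of this one. The sum of the values of a $4$-form on these
planes is, up to a constant, the density of its wedge product with $\omega_K^{n-2}$. Hence
$\int_Y\omega\wedge\omega'\wedge\omega_K^{n-2}=0$ for every closed $\omega'$. By Poincar\'e duality
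and the hard Lefschetz theorem, $\omega$ is exact.
\end{proof}

\subsection{Construction of extremal surfaces}\label{final}

We can now prove the main result.

\begin{theorem}\label{main}
Let $G$ be a connected semisimple Lie group with trivial center and no compact factors. Suppose $G$
has $k\ge1$ Hermitian simple factors, all of tube type, and let $\Gamma$ be an irreducible
cocompact lattice in $G$. Then every $A\in H_2(\Gamma;\Q)$ with $\|A\|_1\ne0$ has an extremal
surface, each component of which is a $\pi_1$-injective closed hyperbolic surface. Furthermore
$$\|A\|_1=2\max_i|\kappa_i(A)|$$
on $H_2(\Gamma;\R)$, so the unit ball is a finite-sided rational polyhedron, the product of a
$k$-cube and a linear subspace.
\end{theorem}
\begin{proof}
Every rational class comes from a torsion-free subgroup of finite index, and \eqref{lower} holds in
any case. So we may assume $\Gamma$ is torsion-free. It suffices to represent a multiple of each
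rational $A$ with $\kappa(A)\ne0$ by injective hyperbolic surfaces which give equality in
\eqref{lower}. Here $\kappa=(\kappa_1,\dots,\kappa_k)$. Such classes are dense, so the formula for
the norm will follow by continuity.

Let $\mathcal H\subset H_2(\Gamma;\R)$ be the convex cone generated by the classes of closed
pieces. There is at least one closed piece. Indeed, Theorem~\ref{mixing} and Lemma~\ref{closing}
give a track of length greater than $n_0$. Apply Lemma~\ref{shorten} to this track and to its
reverse, glue, and use Corollary~\ref{closeup}. By Lemma~\ref{maximal}, $\mathcal H$ lies in the
subspace $W=\{\kappa_1=\dots=\kappa_k\}$, and $\kappa_1>0$ on its generators.

We claim that a class in $H^2(\Gamma;\R)$ which is nonnegative on $\mathcal H$ is a linear
combination of the $\kappa_i$. If $G$ has real rank two, this is Lemma~\ref{flat} together with
Proposition~\ref{rigid}. If the rank is one, then $Y$ is a closed surface and the claim is clear.
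If the rank is at least three, we use the theorem that every class in $H^q(\Gamma;\R)$ is
represented by an invariant form when $q$ is less than the real rank (\cite{BW}, Chapter~VII,
\S~4).

By the claim and the separation theorem, the closure of $\mathcal H$ contains $\ker\kappa$. It is
therefore the half-space $\{\kappa_1\ge0\}$ of $W$. Being convex, $\mathcal H$ contains the open
half-space. A rational point of a cone generated by rational vectors is a nonnegative rational
combination of them. So every rational class with $\kappa_1=\dots=\kappa_k>0$ has a multiple
represented by a union of closed pieces.

The complex structures on the factors were arbitrary. Thus for every sign vector
$\varepsilon\in\{\pm1\}^k$ and rational $s>0$, there are rational classes $A$ with
$\kappa(A)=s\varepsilon$. By Lemma~\ref{maximal}, each of them has a multiple $nA$ represented by
a union of injective hyperbolic surfaces with total Euler characteristic $-ns$.

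Finally, let $A$ be any rational class with $s=\max_i|\kappa_i(A)|>0$. The point $\kappa(A)/s$ lies
in the cube $[-1,1]^k$, so $\kappa(A)=\sum s_\varepsilon\varepsilon$ for some sign vectors
$\varepsilon$ and positive rationals $s_\varepsilon$ with sum $s$. Choose rational classes
$A_\varepsilon$ with $\kappa(A_\varepsilon)=s_\varepsilon\varepsilon$. After adding an element of
$\ker\kappa$ to one of them, we have $A=\sum A_\varepsilon$. For suitable $n$, the disjoint union
of the surfaces representing the classes $nA_\varepsilon$ represents $nA$, and has Euler
characteristic $-ns$. This gives equality in \eqref{lower}.
\end{proof}

\begin{remark}\label{nontube}
The tube type hypothesis cannot be dropped. Let $G=\textnormal{PU}(p,q)$ with $2\le p<q$ and $p+q$
prime, and let $\Gamma$ be an arithmetic lattice defined by a division algebra of degree $p+q$ with
an involution of the second kind. By \cite{BM} and \cite{CO} the norm is again given by the K\"ahler
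class, so the hyperbolic components of an extremal surface would be maximal. A maximal surface group
preserves a subdomain of tube type \cite{BIW}, and so is not Zariski dense. But over its field of
definition, the algebraic group defining $\Gamma$ has no proper connected subgroups other than tori
\cite{GG}. Hence {\em no} class of nonzero norm has an extremal surface.
\end{remark}

\begin{remark}
If $G$ is simple, the proof shows that every rational class with positive Toledo number has a
multiple represented by a union of maximal surfaces. In particular, the component of the class in
$\ker\kappa$ may be as large as one likes, at no cost in the ratio $-\chi/n$. Proposition~\ref{rigid}
is what makes this possible in rank two: enough of the homology is visible in flats, and flats
contribute area without contributing Euler characteristic.
\end{remark}

\end{document}
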